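\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\stmod}{\underline{\mathrm{mod}}\,}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\LL}{LL}

\begin{document}

\begin{center}
{\LARGE\bf On the Loewy length and the radical idealizer length of blocks.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\sc Abstract}:
A $p$-block of a finite group whose defect groups have $p$-rank $r$ has Loewy length at least $1+2r(1-1/p)$. For $p>2r$ this gives the optimal bound $2r+1$ in place of the known bound $r+1$. In particular, for $p\geq 5$ all blocks of Loewy length $4$ have defect $1$. The proof also shows that the group algebra of $(C_p)^r$ has representation dimension $2r$ if $p>2r$. If $p$ is odd and the defect groups are elementary Abelian of order $p^d$, then the radical idealizer chain of the block has length at least $2d-1$, which is again optimal. The blocks of radical idealizer length $2$ are classified for all primes.
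}

\section{Introduction}

Let $k$ be an algebraic closure of $\mathbb{F}_p$, let $R$ be the ring of Witt vectors over $k$, and let $K$ be its quotient field. We fix a finite group $G$ and a block $\Lambda$ of $RG$, with Jacobson radical $J$ and with defect group $D$ of order $p^d$ and $p$-rank $r$. Two integers measure the depth of the radical. The \emph{Loewy length} $\LL(\Lambda)$ is the least $n$ with $J^n\subseteq p\Lambda$. The \emph{radical idealizer length} $l_{rad}(\Lambda)$ counts how often one must replace an order by the idealizer of its radical to get from $\Lambda$ to a hereditary order. We ask how small these numbers can be for a given $D$.

Nebe \cite{Ne1} suggests classifying orders by their radical idealizer length. One has $l_{rad}(\Lambda)\geq d$ (\cite[Corollary 2.10]{Ne1}), with equality for $d\leq 1$ (\cite[Section 11]{Jac}). She describes the first two steps of the chain for symmetric orders and shows that the group ring of a $p$-group has length $2$ exactly when the group has order $4$. The chain of a block with cyclic defect group is studied in \cite{Ne2}. For the Loewy length, Benson's conjecture $\LL(\Lambda)\geq r+1$ was proved by Rouquier \cite{Ro1} for $p=2$ and by Oppermann \cite{Op1} for odd $p$. Okuyama \cite{Oku} determined the blocks of Loewy length $3$. For Loewy length $4$, Koshitani, K\"ulshammer and Sambale \cite{KKS} cut the possible defect groups down to a short list.

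Elementary Abelian $2$-groups attain both lower bounds. We show that for odd primes the bounds can be roughly doubled. The main result (Theorem \ref{loewy}) says that every block satisfies
$$\LL(\Lambda)\ \geq\ 1+2r\Big(1-\frac1p\Big).$$
So $\LL(\Lambda)\geq 2r+1$ for $p>2r$. This settles the case of Loewy length $4$ for all $p\geq 5$ (Corollary \ref{four}). The same argument determines the representation dimension of $k(C_p)^r$ for $p>2r$ (Corollary \ref{repdim}), which was known to lie between $r+1$ and $2r$ (\cite{Op1}, \cite{BeO}).

If $p$ is odd and $D\neq 1$ is elementary Abelian, then
$$l_{rad}(\Lambda)\ \geq\ 2d-1$$
(Theorem \ref{chain}). From this we obtain all blocks with $l_{rad}(\Lambda)=2$ (Theorem \ref{two}). In contrast to the case of $p$-groups, odd primes do occur here. The values $2r+1$ and $2d-1$ are attained for all odd $p$ and all ranks (Proposition \ref{sharp}).

We do not know whether $\LL(\Lambda)\geq 2r+1$ holds for odd $p<2r$. In particular Loewy length $4$ remains open for $p=3$ and $r=2$. For defect groups that are not elementary Abelian, Theorem \ref{chain} gives a weaker bound than $2d-1$.

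\section{The radical idealizer chain of a block}

For a full lattice $L$ in $\A:=K\Lambda$ put $\Id(L):=\{a\in\A \mid aL+La\subseteq L\}$. The \emph{radical idealizer chain} is given by $\Lambda_0:=\Lambda$ and $\Lambda_{i+1}:=\Id(J(\Lambda_i))$. The radicals increase along the chain, and after $l_{rad}(\Lambda)$ steps it stops at a hereditary order, the \emph{head order} (\cite[Section 2]{Ne1}). The construction commutes with Morita equivalences and with unramified extensions of scalars, so our choice of $R$ also covers the blocks of $\mathbb{Z}_pG$.

Let $L^{\#}$ be the dual of $L$ for the bilinear form that takes $(x,y)$ to the coefficient of $1$ in $xy$. Then $\Lambda^{\#}=\Lambda$, and for an over-order $\Gamma$ the dual $\Gamma^{\#}$ is the largest left $\Gamma$-ideal contained in $\Lambda$ (\cite[Theorem 4.3]{Ne1}).

For $\chi\in\Irr(\Lambda)$ let $\epsilon_\chi$ be the corresponding central primitive idempotent of $\A$. Since $k$ is algebraically closed, $\A\epsilon_\chi$ is a matrix ring over $K_\chi:=K(\chi)$, and $K_\chi/K$ is totally ramified. Let $e_\chi$ be its degree, $\wp_\chi$ its prime ideal and $\mathfrak{D}_\chi$ its different. Define $c_\chi$ by
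$$\frac{|G|}{\chi(1)}\,\mathfrak{D}_\chi^{-1}=\wp_\chi^{c_\chi}.$$
A hereditary order $\Gamma$ in $\A$ is the direct sum of its components $\Gamma\epsilon_\chi$. The invertible two-sided ideals of $\Gamma\epsilon_\chi$ are the powers of its radical $\PP_\chi$, and $\PP_\chi^{t_\chi}=\wp_\chi\Gamma\epsilon_\chi$, where the \emph{type} $t_\chi$ is the number of simple $\Gamma\epsilon_\chi$-modules (\cite[Section 39]{Rei}). Jacobinski's conductor formula (\cite[Theorem 4.5]{Ne1}) gives, with duals taken in $\A\epsilon_\chi$,
\begin{equation}\label{cond}
(\PP_\chi^{b})^{\#}=\wp_\chi^{c_\chi-1}\PP_\chi^{1-b}=\PP_\chi^{t_\chi(c_\chi-1)+1-b}\qquad(b\in\mathbb{Z}).
\end{equation}

The next lemma adapts an argument for commutative orders in \cite[Lemma 2.12]{Ne1}, which goes back to Cliff, Plesken and Weiss.

\begin{lemma}\label{head}
Let $\Gamma$ be the head order of $\Lambda$, $\PP:=J(\Gamma)$ and $l:=l_{rad}(\Lambda)$.
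\begin{itemize}
\item[(i)] $J^l\subseteq\Gamma^{\#}$.
\item[(ii)] If $\PP^n\subseteq\Lambda$, then $l\leq n$.
\item[(iii)] If $\PP^n\subseteq p\Gamma$, then $\LL(\Lambda)\leq l+n$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\Lambda_{i+1}J\subseteq\Lambda_{i+1}J(\Lambda_i)\subseteq\Lambda_i$, so the left $\Gamma$-ideal $\Gamma J^l$ lies in $\Lambda$.

(ii) Suppose $\PP^m\subseteq\Lambda_i$ with $m\geq 1$. Then $\PP^m$ is a pro-nilpotent ideal of $\Lambda_i$, so $\PP^m\subseteq J(\Lambda_i)\subseteq\PP$. Hence $\PP^{m-1}$ idealizes $J(\Lambda_i)$ and lies in $\Lambda_{i+1}$. By induction $\Gamma\subseteq\Lambda_n$.

(iii) By (i), $J^{l+n}\subseteq\Gamma^{\#}\PP^n\subseteq p\Gamma^{\#}\subseteq p\Lambda$.
\end{proof}

The defect group enters the lower bounds through one standard fact (\cite[Section 6.2]{Li2}):
\begin{equation}\label{summand}
\mbox{for } P\leq D, \mbox{ the $RP$-$RP$-bimodule $RP$ is isomorphic to a summand of } \Lambda .
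\end{equation}

\section{Powers of the radical for odd primes}

In this section $p$ is odd and $v$ is the valuation with $v(p)=1$. Let $u$ generate a group of order $p$. For a $k\langle u\rangle$-module $M$ let $\nu(M)$ be the number of Jordan blocks of $u$ on $M$ of size greater than $p/2$.

\begin{lemma}\label{jordan}
Let $\OO$ be the valuation ring of a finite extension of $K(\zeta_p)$ and let $\varpi\in\OO$ satisfy $\frac12<v(\varpi)\leq 1$, so that $\overline{\OO}:=\OO/\varpi\OO$ is a $k$-algebra. Let $L$ be an $\OO\langle u\rangle$-lattice with $L/\varpi L\cong\overline{\OO}\otimes_kM$ for a $k\langle u\rangle$-module $M$. Then the trace of $u$ on $L$ is $\dim M-p\,\nu(M)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity and let $m$ be its multiplicity as an eigenvalue of $u$ on $L$. It suffices to show that $m=\nu(M)$.

The $\OO$-module $Q:=L/(u-\zeta)L$ has a free summand of rank $m$. A Jordan block of size $j$ in $M$ contributes the cyclic summand $\OO/(\varpi,(\zeta-1)^j)$ to $Q/\varpi Q$. This summand is isomorphic to $\overline{\OO}$ only if $j/(p-1)\geq v(\varpi)>\frac12$, and then $j>p/2$. So $m\leq\nu(M)$.

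Let $n$ be the number of Jordan blocks of $M$, and let $M'$ be the kernel of a projective cover $(k\langle u\rangle)^n\to M$. Extend scalars to $\overline{\OO}$ and lift to an epimorphism $(\OO\langle u\rangle)^n\to L$. Its kernel $L'$ satisfies $L'/\varpi L'\cong\overline{\OO}\otimes_kM'$, and $\zeta$ has multiplicity $n-m$ on $L'$. A block of size $j$ in $M$ gives a block of size $p-j$ in $M'$. As $p$ is odd, $\nu(M')=n-\nu(M)$. The first part, applied to $L'$, gives $n-m\leq n-\nu(M)$.
\end{proof}

\begin{theorem}\label{powers}
Let $p$ be odd and $d>0$. Then $J^{2n-1}\not\subseteq p^n\Gamma$ for every order $\Gamma\supseteq\Lambda$ in $\A$ and every $n\geq 1$.
\end{theorem}

\begin{proof}
Assume that $J^{2n-1}\subseteq p^n\Gamma$. Let $\OO$ be the valuation ring of a finite extension of $K(\zeta_{|G|})$ that contains an element $\varpi$ with $\varpi^{2n-1}=p^n$. Then $\frac12<v(\varpi)\leq 1$ and $(\varpi^{-1}J)^{2n-1}\subseteq\Gamma$.

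For $\chi\in\Irr(\Lambda)$ choose an $\OO G$-lattice $L_0$ affording $\chi$. The sum $L:=\sum_{i\geq0}\varpi^{-i}J^iL_0$ is bounded, so it is again such a lattice, and $JL\subseteq\varpi L$. Thus $L/\varpi L$ is $\overline{\OO}$-free and is a module for $\overline{\OO}\otimes_k\Lambda/J$, a product of matrix rings over $\overline{\OO}$. Therefore
$$L/\varpi L\ \cong\ \overline{\OO}\otimes_k\bigoplus_\varphi S_\varphi^{\,d_{\chi\varphi}},$$
where the $S_\varphi$ are the simple $\Lambda$-modules and the $d_{\chi\varphi}$ are the decomposition numbers.

Let $u\in D$ have order $p$. By Lemma \ref{jordan}, $\chi(u)=\sum_\varphi d_{\chi\varphi}\beta_\varphi$ with the integers $\beta_\varphi:=\dim S_\varphi-p\,\nu(S_\varphi)$. The projective characters $\sum_\chi d_{\chi\varphi}\chi$ vanish at $u$. Hence
$$\sum_{\chi\in\Irr(\Lambda)}|\chi(u)|^2=\sum_\varphi\beta_\varphi\sum_\chi d_{\chi\varphi}\,\chi(u)=0 .$$
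The left hand side is the trace of conjugation by $u$ on $\Lambda$. For this action $\Lambda$ is a summand of $RG$, hence a permutation lattice, and by (\ref{summand}) it has a trivial summand. So the trace is positive, a contradiction.
\end{proof}

\begin{theorem}\label{chain}
Let $p$ be odd, let $D$ have exponent $p^a>1$, and let $h$ be the largest height of a character in $\Irr(\Lambda)$. Then
$$l_{rad}(\Lambda)\geq 2(d-h-a)+1 .$$
In particular $l_{rad}(\Lambda)\geq 2d-1$ if $D$ is elementary Abelian.
\end{theorem}

\begin{proof}
Put $m:=d-h-a$. We may assume $m\geq 1$. Every $\chi\in\Irr(\Lambda)$ vanishes on the elements whose $p$-part is not conjugate into $D$, so $K_\chi\subseteq K(\zeta_{p^a})$ and $v(e_\chi)\leq a-1$. The exponent of the different is at most $e_\chi-1+e_\chi v(e_\chi)\leq ae_\chi-1$ (\cite[III, \S6]{Ser}). Hence $c_\chi-1\geq me_\chi$.

Let $\Gamma$ be the head order and $\PP:=J(\Gamma)$. By (\ref{cond}), $\Gamma^{\#}\subseteq p^m\PP$. If $l_{rad}(\Lambda)\leq 2m$, then $J^{2m}\subseteq p^m\PP$ by Lemma \ref{head}(i). Choose $N$ with $\PP^N\subseteq p\Gamma$. Then $J^{2mN}\subseteq p^{mN+1}\Gamma$, which contradicts Theorem \ref{powers} for $n=mN+1$.

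For Abelian $D$ one has $h=0$ by Kessar and Malle \cite{KeM}. For $d\leq2$ this is already due to Brauer and Feit \cite{BrF}.
\end{proof}

\section{Blocks with radical idealizer length 2}

In this section $p$ is arbitrary. We first show that length $2$ can be tested in each simple component separately.

\begin{prop}\label{crit}
Let $d\geq 2$. Then $l_{rad}(\Lambda)=2$ if and only if every $\Lambda\epsilon_\chi$ lies in a hereditary order whose type and radical satisfy
$$t_\chi(c_\chi-1)+1=2b_\chi\quad\mbox{and}\quad J\epsilon_\chi\subseteq\PP_\chi^{b_\chi}$$
for some positive integer $b_\chi$.
\end{prop}

\begin{proof}
As $l_{rad}(\Lambda)\geq2$, the order $\Lambda_1$ is not hereditary. Put $I:=J(\Lambda_1)$. By \cite[Theorems 5.1 and 6.4]{Ne1} we have $\Lambda_1=J^{\#}$, $I=I^{\#}$ and $\Lambda_2^{\#}=I^2$.

Suppose that $\Lambda_2$ is hereditary. Then $I$ is a $\Lambda_2$-ideal whose square is invertible by (\ref{cond}). So $I$ is invertible, say $I=\bigoplus\PP_\chi^{b_\chi}$, with $b_\chi>0$ as $I$ is pro-nilpotent. The two conditions express that $I^2=\Lambda_2^{\#}$ and $J\subseteq I$.

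Conversely let $\Gamma$ be the direct sum of the given hereditary orders and put $I':=\bigoplus\PP_\chi^{b_\chi}$. By (\ref{cond}), $I'$ is self-dual and $\Gamma^{\#}=I'^2$. So $\Gamma^{\#}$ is a pro-nilpotent ideal of $\Lambda$, and $\Gamma^{\#}\subseteq J\subseteq I'$. Dualizing gives $I'\subseteq\Lambda_1\subseteq\Gamma$. Hence $I'$ is a pro-nilpotent ideal of $\Lambda_1$ and $I'\subseteq I$. Both lattices are self-dual, so $I=I'$ and $\Lambda_2=\Gamma$.
\end{proof}

\begin{theorem}\label{two}
One has $l_{rad}(\Lambda)=2$ if and only if one of the following holds.
\begin{itemize}
\item[(a)] $p=2$ and $\Lambda$ is Morita equivalent to $R[C_2\times C_2]$ or to $RA_4$.
\item[(b)] $D\cong C_{p^2}$, the Brauer tree has $p-1$ edges, its exceptional vertex is a leaf, and all its vertices have valency at most $3$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $l_{rad}(\Lambda)\geq d$, with equality for $d\leq1$, we may assume $d=2$. Theorem \ref{chain} excludes $D\cong C_p\times C_p$ for odd $p$.

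Let $D\cong C_2\times C_2$. By \cite{Li1}, $\Lambda$ is Morita equivalent to $RD$, to $RA_4$ or to the principal block of $RA_5$. In these blocks $K_\chi=K$ and $c_\chi=2$ for all $\chi$. In the first two, every $\chi$ is afforded by a lattice on which the normal subgroup $D$ acts by diagonal signs. So $JL\subseteq 2L$ for this lattice $L$, and Proposition \ref{crit} applies with $t_\chi=b_\chi=1$.

For $A_5$ take $\chi$ of degree $3$. Its modular constituents have degrees $1$ and $2$, so $t_\chi\leq2$. Length $2$ would force $t_\chi=b_\chi=1$, and hence a lattice $L$ with $L/2L$ semisimple. In an adapted basis the off-diagonal blocks of the representation are divisible by $2$. So the diagonal block of size $2$ defines a representation $A_5\to SL_2(R/4R)$ that is faithful modulo $2$. The image $g$ of an involution satisfies $\mathrm{trace}(g)\,g=g^2+1=2$. But $1$ and $g$ are linearly independent over $R/4R$, a contradiction.

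Now let $D\cong C_{p^2}$, and let the Brauer tree have $e$ edges, where $e$ divides $p-1$. We use Plesken's description of the components (\cite[Chapter VIII]{Ple}, see also \cite[Section 2]{Ne2}) and pass to the basic order. Let $\chi$ belong to a vertex of valency $n$. Then $\Lambda\epsilon_\chi=T[\gamma]\subseteq K_\chi^{n\times n}$, where $T$ is the ring of integral diagonal matrices and $\gamma$ is a monomial matrix that permutes the coordinates cyclically. Its radical is generated by $\wp_\chi$ and $\gamma$. There are two cases.
\begin{itemize}
\item If $\chi$ is not exceptional, then $K_\chi=K$ and $\gamma^n=p^2$. Here $c_\chi=2$.
\item If $\chi$ is exceptional, then $K_\chi$ is the subfield of index $e$ in $K(\zeta_p)$ or in $K(\zeta_{p^2})$, and $\gamma^n$ is a prime element of $K_\chi$. The differents of these cyclotomic fields have exponents $p-2$ and $p(2p-3)$, and the fields are tamely ramified over $K_\chi$. In both cases this gives $c_\chi=1+(p-1)/e$.
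\end{itemize}
If $l_{rad}(\Lambda)=2$, then $\gamma^2\in\wp_\chi^{c_\chi-1}\PP_\chi$ by Lemma \ref{head}(i) and (\ref{cond}). So the eigenvalues of $\gamma^2$ have $\wp_\chi$-adic valuation greater than $c_\chi-1$. This means $4/n>1$ in the first case and $2/n>(p-1)/e$ in the second, which is (b).

Conversely assume (b), so that all $c_\chi$ equal $2$. We check Proposition \ref{crit}. If $n=1$, then $\Lambda\epsilon_\chi$ is a maximal order and $t_\chi=b_\chi=1$. If $n=2$, take the maximal order $T[\gamma/p]$, again with $t_\chi=b_\chi=1$. If $n=3$, put $\delta:=p\gamma^{-1}$. Then $\delta^3=p$ and $\gamma=\delta^2$. The order $T[\delta]$ is hereditary of type $3$ with radical generated by $\delta$, and $b_\chi=2$ works.
\end{proof}

The principal $3$-block of $SL_2(8)$ is an example for (b).

\section{The Loewy length}

Let $A$ be a self-injective $k$-algebra and $U$ an $A$-module, both of finite dimension. An object of the stable category $\stmod A$ is \emph{built from $U$ in $n$ steps} if it is a summand of an iterated extension of $n$ objects, each a finite sum of shifts of summands of $U$. The \emph{dimension} $\dim\stmod A$ is the least $n$ such that, for some $U$, all objects are built from $U$ in $n+1$ steps (\cite{Ro2}). We use the ghost lemma in the form of \cite[Lemma 4.11]{Ro2}: a composite of $n$ natural transformations of cohomological functors, each vanishing on all shifts of $U$, vanishes on every object built from $U$ in $n$ steps.

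Two sources of such transformations are known. Oppermann \cite{Op1}, \cite{Op2} uses the parameters of a family of modules, and Bergh, Iyengar, Krause and Oppermann \cite{BIKO} use cohomology operators. The point of the following proof is that, for a suitable family, the two contributions add up.

\begin{prop}\label{dim}
\begin{itemize}
\item[(a)] Let $A$ be the group algebra of $\prod_{i=1}^m(C_{q_i})^{q_i}$, where the $q_i>1$ are powers of $p$, and put $c:=\sum_i(q_i-1)$. Then $\dim\stmod A\geq 2c-1$.
\item[(b)] Let $A$ be the group algebra of $(C_p)^r$, where $p\geq 2r$. Then $\dim\stmod A\geq 2r-2$.
\end{itemize}
\end{prop}

\begin{proof}
In case (a) put $n_i:=q_i$ and $c':=c$. In case (b) put $m:=1$, $q_1:=p$, $n_1:=r$, $c:=r-1$ and $c':=r$. In both cases $c=\sum_i(n_i-1)$ and
$$A=k[\,y_i,\,x_{ij}\mid 1\leq i\leq m,\ 1\leq j<n_i\,]/(y_i^{q_i},\,x_{ij}^{q_i}).$$
We regard $A$ as a Hopf algebra in which all these generators are primitive. Put $n:=c+c'-1$ and fix $U$. We construct an object that is not built from $U$ in $n$ steps.

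\smallskip\noindent\emph{The family.}
Let $C:=k[a_{ij}]$ be a polynomial ring in $c$ variables. The elements $z_{ij}:=x_{ij}-a_{ij}y_i$ of $C\otimes A$ are primitive. They satisfy $z_{ij}^{q_i}=0$, because $q_i$ is a power of $p$. So, as Hopf algebras over $C$,
$$C\otimes A=C\otimes A'\otimes A'',\qquad A':=k[y_i]/(y_i^{q_i}),\quad A'':=k[z_{ij}]/(z_{ij}^{q_i}).$$
Put $M':=k[y_1,\ldots,y_m]/(y_i^{n_i})$, and let $X:=C\otimes M'\otimes k$ be the $C\otimes A$-module on which all $z_{ij}$ act as zero.

The cohomology ring of $k[z]/(z^q)$ is free over a polynomial ring $k[t]$, $\deg t=2$, with basis $1,s$, where $\deg s=1$. Let $s_{ij}$ be the class $s$ for $z_{ij}$. Let $T$ be the polynomial ring generated by the classes $t$ for all $z_{ij}$ and, in case (b), also for $y_1$. It has $c'$ variables. By the K\"unneth formula
$$E:=\Ext^*_{A'\otimes A''}(M'\otimes k,M'\otimes k)=\Ext^*_{A'}(M',M')\otimes\Ext^*_{A''}(k,k).$$
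In case (a), $M'=A'$ and the first factor is $M'$ in degree $0$. In case (b), $y_1^r$ and $y_1^{p-r}$ both annihilate $M'$, so the first factor is $M'$ in every degree and is free over $k[t]$. In both cases $E$ is a free $T$-module, with a basis that contains
$$\omega:=\prod_{i,j}y_is_{ij}=\pm\prod_iy_i^{n_i-1}\prod_{i,j}s_{ij}.$$

\smallskip\noindent\emph{Choice of a point.}
Let $\DD$ be the bounded derived category of finite dimensional $A$-modules, and write $\Ext_A^*$ also for graded morphisms between complexes. Put $S:=C\otimes T$, a graded ring with $C$ in degree $0$. For $W\in\DD$ and a $C\otimes A$-module $Y$, the group $\Ext^*_A(W,Y)=\Ext^*_{C\otimes A}(C\otimes W,Y)$ is an $S$-module by the cup product, naturally in $W$ and $Y$.

The K\"unneth formula shows that $\Ext^*_A(k,X)$ is finitely generated over $S$. By induction on the length of $U$, so is $\Ext_A^*(U,X)$. Hence there is a homogeneous $0\neq w\in S$ of positive degree such that $\Ext^*_A(U,X)[w^{-1}]$ is free over $S[w^{-1}]$.

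Choose $(\alpha,\lambda)\in k^c\times k^{c'}$ with $w(\alpha,\lambda)\neq0$. Then $\lambda\neq0$. Let $f_1,\ldots,f_c$ be the elements $a_{ij}-\alpha_{ij}$, and let $f_{c+1},\ldots,f_n$ be a basis of the linear forms in $T$ that vanish at $\lambda$. Then $f_1,\ldots,f_n$ is a regular sequence in $S[w^{-1}]$ with non-zero quotient.

Specializing $a_{ij}$ to $\alpha_{ij}$ identifies $A$ with $A'\otimes A''$. Then $T$ acts on $\DD$ by the cup product, and we let $S$ act on $\DD$ through the specialization $S\to T$. For $C\otimes A$-modules killed by $f_1,\ldots,f_c$ the two actions agree.

\smallskip\noindent\emph{The ghost maps.}
For $0\leq i\leq c$ put $Y_i:=X/(f_1,\ldots,f_i)X$. Then $M:=Y_c$ is the $A$-module $M'\otimes k$. For $c<i\leq n$ let $Y_i\in\DD$ be the cone of $f_i:Y_{i-1}[-2]\to Y_{i-1}$. So each $Y_i$ is the cone of $f_i$ on $Y_{i-1}$. Let $g_i$ be the connecting morphism from $Y_i$ to a shift of $Y_{i-1}$, and put
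$$H(W,Y_i):=\Ext^*_A(W,Y_i)[w^{-1}].$$
As $w$ has positive degree, the cohomological functors $H(-,Y_i)$ vanish on perfect complexes. So they are defined on $\stmod A$, the quotient of $\DD$ by the perfect complexes.

Since $H(U,X)$ is free, the long exact sequences show by induction that $f_i$ is injective on $H(U,Y_{i-1})$ and that $H(U,Y_i)=H(U,X)/(f_1,\ldots,f_i)H(U,X)$. In particular $g_i$ induces the zero map $H(U,Y_i)\to H(U,Y_{i-1})$.

Suppose that $Z:=Y_n$ is built from $U$ in $n$ steps. Applying the ghost lemma to the identity of $Z$ gives
\begin{equation}\label{ghost}
g_1g_2\cdots g_n=0\quad\mbox{in } H(Z,X).
\end{equation}

\smallskip\noindent\emph{The composite is not zero.}
Let $\pi:X\to M$ be the projection. The class $\pi g_1\cdots g_c\in E$ is the image of a generator of $\Ext_C^c(k,k)$ under the exact functor $X\otimes_C-$. This generator is the product of the $c$ classes of degree $1$ given by the coordinate directions. In the direction $a_{ij}$ we obtain the extension $M\otimes k[\varepsilon]/(\varepsilon^2)$ of $M$ by $M$, on which $x_{ij}-\alpha_{ij}y_i$ acts as $\varepsilon y_i$ and the other generators act as on $M$. Its class is $\pm y_is_{ij}$. Therefore $\pi g_1\cdots g_c$ is a non-zero scalar multiple of $\omega$.

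The module $H(M,M)=E[w^{-1}]$ is free over $T[w^{-1}]$, so $f_{c+1},\ldots,f_n$ is a regular sequence on it. The long exact sequences for $H(-,M)$ now show that composing with $g_{c+1}\cdots g_n$ induces an isomorphism
$$H(M,M)/(f_{c+1},\ldots,f_n)H(M,M)\ \longrightarrow\ H(Z,M).$$
The basis element $\omega$ is not zero on the left hand side. Hence $\pi g_1\cdots g_n\neq0$ in $H(Z,M)$, contradicting (\ref{ghost}).
\end{proof}

Part (a) only concerns groups of a special shape. We reach them by taking tensor powers, which multiply $\LL(\Lambda)-1$ by the number of factors. Tensor powers of related algebras are used to bound dimensions of triangulated categories in \cite{ElL}.

\begin{theorem}\label{loewy}
Suppose that $D$ has a subgroup $P\cong C_{q_1}\times\cdots\times C_{q_m}$ with all $q_i>1$. Then
$$\LL(\Lambda)\ \geq\ 1+2\sum_{i=1}^m\Big(1-\frac1{q_i}\Big).$$
In particular $\LL(\Lambda)\geq 1+2r(1-1/p)$, and $\LL(\Lambda)\geq 2r+1$ if $p>2r$.
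\end{theorem}

\begin{proof}
Put $N:=\LL(\Lambda)-1$ and $\sigma:=\sum_i(1-1/q_i)$, and let $j$ be a common multiple of the $q_i$. The group $P^j$ is the product of $j/q_i$ copies of $(C_{q_i})^{q_i}$ for $1\leq i\leq m$. So Proposition \ref{dim}(a) applies to $A:=(kP)^{\otimes j}$ with $c=j\sigma$.

The algebra $B:=(\Lambda/p\Lambda)^{\otimes j}$ has Loewy length $jN+1$. By (\ref{summand}), $A$ is isomorphic to a summand of $B$ as an $A$-$A$-bimodule. Hence every $A$-module $Z$ is a summand of $B\otimes_AZ$. The radical series of this $B$-module shows that $Z$ is built in $jN+1$ steps from the $A$-module $B/J(B)$. Therefore
$$jN\ \geq\ \dim\stmod A\ \geq\ 2j\sigma-1 .$$
Letting $j$ tend to infinity gives $N\geq2\sigma$. For the last statements take $P\cong(C_p)^r$ and use that $\LL(\Lambda)$ is an integer.
\end{proof}

\begin{cor}\label{repdim}
For $p>2r>0$ the algebra $k(C_p)^r$ has representation dimension $2r$, and its stable category has dimension $2r-2$.
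\end{cor}

\begin{proof}
The representation dimension of a non-semisimple self-injective algebra $A$ is at least $\dim\stmod A+2$ (\cite{Ro1}). For $k(C_p)^r$ it is at most $2r$ (\cite{BeO}). Now use Proposition \ref{dim}(b).
\end{proof}

\section{Blocks of small length}

\begin{cor}\label{four}
Let $p\geq5$. Then $\LL(\Lambda)=4$ if and only if $|D|=p$ and the largest product of the valency and the multiplicity of a vertex of the Brauer tree is $3$.
\end{cor}

\begin{proof}
If $r\geq2$, then $\LL(\Lambda)\geq5$ by Theorem \ref{loewy}. So we may assume that $D\neq1$ is cyclic. The Loewy length of a Brauer tree algebra exceeds the largest such product by $1$. If $|D|>p$, then the exceptional multiplicity is at least $(p^2-1)/(p-1)>3$.
\end{proof}

Finally we exhibit blocks that attain our bounds. The proof uses the classical duality argument behind the real stem of a Brauer tree.

\begin{prop}\label{sharp}
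Let $p$ be odd and let $D\neq1$ be elementary Abelian. Assume that all irreducible ordinary and Brauer characters of $\Lambda$ are real, that $K_\chi=K$ for all $\chi$, and that all decomposition numbers are at most $1$. Then
$$l_{rad}(\Lambda)=2d-1\quad\mbox{and}\quad\LL(\Lambda)\leq 2d+1,$$
and $\LL(\Lambda)=2d+1$ if $p>2d$.
\end{prop}

\begin{proof}
The anti-automorphism $g\mapsto g^{-1}$ preserves $\Lambda$, and hence the head order $\Gamma$. Let $V$ be the simple $\A$-module affording $\chi$. It carries a non-degenerate $G$-invariant bilinear form. The $\Gamma$-lattices in $V$ form a chain $(L_i)_{i\in\mathbb{Z}}$ with $L_{i+t_\chi}=pL_i$, and dualizing takes $L_i$ to $L_{n-i}$ for some $n$.

All simple $\Lambda$-modules are self-dual, so $L_i/L_{i+1}$ and $L_{n-i-1}/L_{n-i}$ have the same composition factors. As $L_0/pL_0$ is multiplicity free, $i\equiv n-i-1\pmod{t_\chi}$ for all $i$. Hence $t_\chi\leq2$.

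Since $c_\chi\leq d$, formula (\ref{cond}) gives $J(\Gamma)^{2d-1}\subseteq\Gamma^{\#}\subseteq\Lambda$. Also $J(\Gamma)^2\subseteq p\Gamma$. Lemma \ref{head} yields $l_{rad}(\Lambda)\leq2d-1$ and $\LL(\Lambda)\leq2d+1$. The reverse inequalities are Theorems \ref{chain} and \ref{loewy}.
\end{proof}

The proposition applies to the principal block of the direct power $(S_p)^d$ of the symmetric group, for every odd $p$ and every $d$. This block has Loewy length exactly $2d+1$, because the principal block of $S_p$ has Loewy length $3$. It also applies to all blocks of symmetric groups of weight $w\in\{2,3\}$ with $w<p$, whose decomposition numbers are at most $1$ by \cite{Sco} and \cite{Fay}. These have radical idealizer length $3$ and $5$, respectively.

\end{document}
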